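\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\bm A}
\newcommand{\bB}{\bm B}
\newcommand{\bD}{\bm D}
\newcommand{\bH}{\bm H}
\newcommand{\bI}{\bm I}
\newcommand{\bK}{\bm K}
\newcommand{\bM}{\bm M}
\newcommand{\bP}{\bm P}
\newcommand{\bQ}{\bm Q}
\newcommand{\bR}{\bm R}
\newcommand{\bS}{\bm S}
\newcommand{\bU}{\bm U}
\newcommand{\bV}{\bm V}
\newcommand{\bW}{\bm W}
\newcommand{\bX}{\bm X}
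\newcommand{\bY}{\bm Y}
\newcommand{\bZ}{\bm Z}
\newcommand{\be}{\bm e}
\newcommand{\bv}{\bm v}
\newcommand{\brho}{\bm\rho}
\newcommand{\bPi}{\bm\Pi}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\wt}{\widetilde}
\newcommand{\Don}{\Delta_{\mathrm{on}}}
\newcommand{\Ddet}{\Delta_{\mathrm{det}}}
\DeclareMathOperator{\Tr}{Tr}

\title{The Online Kadison--Singer Problem:\\ Asymptotics and an Optimal Algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much of the Kadison--Singer theorem of Marcus, Spielman, and Srivastava survives when signs must be chosen online. Vectors $\bv_t\in\RR^n$ with $\sum_t\bv_t\bv_t^\top=\bI$ and $\|\bv_t\|^2\le\eps$ are fixed in advance and revealed one at a time.
First, we give an efficient randomized algorithm achieving $\|\sum_t x_t\bv_t\bv_t^\top\|=O(\sqrt{\eps\log\log n})$, whereas earlier online methods give no nontrivial bound unless $\eps\lesssim1/\log n$. The algorithm also handles matrices of any rank. It signs most inputs at random and passes the rest to the matrix hyperbolic cosine algorithm, in a form that splits into blocks of polylogarithmic dimension.
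Second, we prove a matching lower bound. The optimal online discrepancy is $\Theta(\min\{1,\sqrt{\eps\log\log n}\})$ for all $\eps\ge(\log n)^{-0.99}$, and the threshold for nontrivial online signing is $\eps=\Theta(1/\log\log n)$.
\end{abstract}

\tableofcontents

\section{Introduction}

We first recall the offline form of our question. Call $\bv_1,\dots,\bv_T\in\RR^n$ an \emph{$(n,\eps)$-frame} if $\sum_t\bv_t\bv_t^\top=\bI$ and $\|\bv_t\|^2\le\eps$ for all $t$. The \emph{discrepancy} of signs $x_1,\dots,x_T\in\{\pm1\}$ is
\begin{equation}
\Big\|\sum_{t=1}^T x_t\bv_t\bv_t^\top\Big\|.
\end{equation}
It never exceeds $1$, and it is small when the signs split the frame into two parts that each sum to nearly $\bI/2$. Weaver \cite{Wea04} reduced the Kadison--Singer problem to showing (over $\mathbb C$) that, for a small enough constant $\eps$, the discrepancy can be kept away from $1$ in every dimension. This was proved in the following strong form.

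\begin{theorem}[Marcus, Spielman, and Srivastava \cite{MSS15}]\label{thm:mss}
Every $(n,\eps)$-frame has a signing of discrepancy $O(\sqrt\eps)$.
\end{theorem}

\noindent
The point is the absence of $n$: independent random signs only guarantee $O(\sqrt{\eps\log n})$.

Polynomial-time algorithms for Theorem~\ref{thm:mss} have recently been found \cite{EJ26,Kat26,JSS26}. All of them need the whole frame before they start. The next question is what can be done \emph{online}, when $x_t$ must be fixed before $\bv_{t+1}$ is seen. We work against an \emph{oblivious} adversary, who knows the algorithm but chooses the input without seeing its random bits. For vector balancing this model is now well understood, through a line of work \cite{ALS21,KRR24} leading to the following result.

\begin{theorem}[Aden-Ali \cite{AA26}]\label{thm:triplet}
There is a linear-time online algorithm that, on any fixed $\bm u_1,\dots,\bm u_T\in\RR^d$ of norm at most $1$, outputs random signs such that $\sum_t x_t\bm u_t$ is a sum of three (dependent) standard Gaussian vectors.
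\end{theorem}

For online balancing in the operator norm, Kunisky and Zhang \cite{KZ23} developed two tools in the course of treating i.i.d.\ random inputs. One is the \emph{matrix hyperbolic cosine (MHC) algorithm} of Zouzias \cite{Zou12}, which they showed can do far better than its worst-case guarantee when the input has additional structure. The other is to vectorize the matrices and apply a result like Theorem~\ref{thm:triplet}. On an arbitrary frame, these tools give discrepancy of order
\begin{equation}\label{eq:known}
\sqrt{\eps\log n}\qquad\text{and}\qquad\sqrt\eps+(\eps\log n)^{3/4},
\end{equation}
respectively; the second bound also uses \cite{BBvH23} (see Lemma~\ref{lem:mhc} and Proposition~\ref{prop:vec}). Both are vacuous once $\eps\gtrsim1/\log n$, and in particular in Weaver's regime of constant $\eps$. We know of no better upper bound, and of no lower bound ruling out an online Theorem~\ref{thm:mss}. We show that the truth lies strictly between these possibilities: the dimension does enter, but only through $\log\log n$.

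\subsection{Notation}

Vectors and matrices are set in bold. We write $\|\cdot\|$, $\|\cdot\|_F$, and $\|\cdot\|_*$ for the operator, Frobenius, and nuclear norms, and $|\bA|=(\bA^2)^{1/2}$ for symmetric $\bA$. For a block matrix $\bK$, the submatrix with block rows in $I$ and block columns in $J$ is $\bK_{I,J}$. Logarithms are natural. The constants implicit in $O(\cdot)$, $\lesssim$, $\gtrsim$, and $\asymp$ are absolute unless a subscript says otherwise.

\subsection{Main Results: Discrepancy Asymptotics}

\begin{definition}[Online discrepancy]
Let $\Don(n,\eps)$ be the infimum of those $D$ such that, for every $T$, some randomized online algorithm achieves discrepancy at most $D$ with probability at least $\frac12$ on each $(n,\eps)$-frame of length $T$. Define $\Ddet(n,\eps)$ in the same way for deterministic algorithms.
\end{definition}

\begin{theorem}[Online Kadison--Singer]\label{thm:main}
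For all sufficiently large $n$ and all $\eps\in(0,1]$:
\begin{enumerate}
\item $\Don(n,\eps)\lesssim\sqrt{\eps\log\log n}$.
\item If $\eps\ge4/\log n$, then $\Don(n,\eps)\gtrsim\min\{1,\sqrt{\eps\log(\eps\log n)}\}$.
\item If $\eps\ge6/\log\log n$, then $\Don(n,\eps)\ge1-O(1/\sqrt{\log\log n})$.
\end{enumerate}
\end{theorem}

\noindent
Thus, for any fixed $\gamma>0$,
\begin{equation}
\Don(n,\eps)\asymp_\gamma\min\big\{1,\sqrt{\eps\log\log n}\big\}\qquad\text{whenever }(\log n)^{-1+\gamma}\le\eps\le1.
\end{equation}
In particular, the best constant in an online Theorem~\ref{thm:mss} is $\sup_\eps\Don(n,\eps)/\sqrt\eps\asymp\sqrt{\log\log n}$. Also, for any fixed $D\in(0,1)$, the largest $\eps$ at which discrepancy $D$ can be guaranteed online is of order $1/\log\log n$.

Randomness is needed for the improvement over \eqref{eq:known}.

\begin{proposition}[Deterministic algorithms]\label{prop:det}
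For all sufficiently large $n$ and all $\eps\in(0,1]$, we have $\Ddet(n,\eps)\asymp\min\{1,\sqrt{\eps\log n}\}$.
\end{proposition}

\begin{rem}[Very short vectors]
For $\eps\le(\log n)^{-3}$, the second bound in \eqref{eq:known} is already $O(\sqrt\eps)$. In the window $(\log n)^{-3}\le\eps\le(\log n)^{-1+o(1)}$, we do not determine the order of $\Don(n,\eps)$ for each individual $\eps$.
\end{rem}

\subsection{Main Results: Deferred Hyperbolic Cosine Algorithm}

Our upper bound requires neither isotropy nor rank one.

\begin{theorem}[General analysis]\label{thm:alg}
There is an absolute constant $C$ and a randomized online algorithm that, given $n$, $T$, $\sigma>0$, and $\delta\in(0,\frac12]$, has the following guarantee. For any fixed symmetric $\bA_1,\dots,\bA_T\in\RR^{n\times n}$ with
\begin{equation}\label{eq:var}
\sum_{t=1}^T\|\bA_t\|_*\,|\bA_t|\preceq\sigma^2\bI,
\end{equation}
with probability at least $1-\delta$,
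\begin{equation}
\Big\|\sum_{t=1}^Tx_t\bA_t\Big\|\le C\sigma\sqrt{\log\log(8n/\delta)}.
\end{equation}
\end{theorem}

\noindent
For rank-one inputs, the left side of \eqref{eq:var} is the usual variance $\sum_t\bA_t^2$. A prefix padded with zeros is again a valid input, so replacing $\delta$ by $\delta/T$ controls all prefixes at once. The algorithm runs in polynomial time, counting real arithmetic, elementary functions, eigendecompositions, and random samples at unit cost.

Let us describe the idea. In \cite{KZ23}, the structure that helps the MHC algorithm is anti-concentration of the incoming matrix. An adversary can remove this (Section~\ref{sec:potential}), so we supply a different structure. If the inputs live in mutually orthogonal blocks, then the greedy rule acts on each block separately, \emph{without being told what the blocks are}. It then pays the logarithm of the block dimension instead of $\log n$. Our task is to create blocks of polylogarithmic dimension in an input that has none.

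After a normalization, the main case is that of $\bA_t\succeq\bm0$ with traces $\tau_t\in[L^{-2},1/z]$, where $L\approx\log(n/\delta)$ and $z\asymp\sqrt{\log L}$. Algorithm~\ref{alg} signs these at random as long as their sum $\bS$ stays comfortably between moving barriers $\pm\bZ$. An input that sees a nearby barrier raises an \emph{alarm}. It is then \emph{deferred} to the MHC algorithm, as are all later inputs that overlap it noticeably. (A deferred input still receives its sign at once.) A ratio of determinants shows that any $k$ given inputs all raise alarms with probability at most $L^{-90k}$. From this we deduce that the deferred inputs nearly split into small orthogonal blocks.

\begin{algorithm}[ht]
\caption{Deferred MHC algorithm for inputs of medium trace.}\label{alg}
$\bZ\gets z\bI$, \ $\bS\gets\bm0$, \ $\sE\gets\emptyset$\;
\For{$t=1,2,\dots$}{
 read $\bA_t$, and set $\tau_t\gets\Tr\bA_t$ and $\brho_t\gets\bA_t/\tau_t$\;
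 \uIf{$\Tr(\brho_e\brho_t)\ge L^{-2}$ for some $e\in\sE$}{defer $t$\;}
 \uElseIf{$z\Tr(\brho_t(\bZ\pm\bS)^{-1})>20$ for either choice of $\pm$}{
   add $t$ to $\sE$, set $\bZ\gets\bZ+z\brho_t$, and defer $t$\;}
 \Else{draw $x_t\in\{\pm1\}$ uniformly, and set $\bS\gets\bS+x_t\bA_t$ and $\bZ\gets\bZ+z\tau_t\bA_t$\;}
 if $t$ was deferred, choose $x_t$ by the MHC rule in Claim 4 of Section~\ref{sec:proof}\;
}
\end{algorithm}

We record two applications. The first is an online form of the partition theorem of \cite{MSS15}, whose offline bound is $(1/\sqrt r+\sqrt\eps)^2$.

\begin{corollary}[Partitions]\label{cor:part}
Let $r$ be a power of $2$. An $(n,\eps)$-frame can be partitioned online into parts $J_1,\dots,J_r$ so that, with probability at least $1-\delta$, for all $i$,
\begin{equation}
\Big\|\sum_{t\in J_i}\bv_t\bv_t^\top\Big\|\le\Big(\frac1{\sqrt r}+O\big(\sqrt{\eps\log\log(8nr/\delta)}\big)\Big)^2.
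\end{equation}
\end{corollary}

\noindent
The second concerns the signing problem of Bilu and Linial \cite{BL06}.

\begin{corollary}[Graph signings]\label{cor:graph}
The edges of an unknown simple graph with $n\ge3$ vertices and maximum degree at most $d$ can be signed online so that, with probability at least $1-1/n$, the signed adjacency matrix has norm $O(\sqrt{d\log\log n})$ at all times.
\end{corollary}

\subsection{Related Work}

\paragraph{Offline spectral discrepancy}
Kyng, Luh, and Song \cite{KLS20} proved the bound $O(\sigma)$ under \eqref{eq:var} for rank-one matrices. Jadbabaie, Saberi, and Sra \cite{JSS26} obtained it in polynomial time for positive semidefinite matrices of any rank, and we use their variance parameter. Their graph signing algorithm inserts vertices one at a time, but it revises earlier decisions and so is not online. Determinantal weights are also central to the proof of the Matrix Spencer conjecture by Akbas and Sra \cite{AS26}.

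\paragraph{Online discrepancy}
Hyperbolic cosine potentials go back to Spencer \cite{Spe77}. The MHC algorithm is analyzed on random inputs in \cite{KZ23,KOWZ24}, and the online threshold for Gaussian matrices is studied in \cite{KL26}. For vectors, Altschuler and Tikhomirov proved an online Spencer theorem \cite{AT26} and found a $\log\log n$ lower bound for sparse random inputs \cite{AT25}. Those results concern the $\ell^\infty$ norm, where the directions to be controlled are known in advance.

\paragraph{Sources of the techniques}
Moving barriers are due to Batson, Spielman, and Srivastava \cite{BSS12}. Cohen, Musco, and Pachocki \cite{CMP20} ran a randomized barrier method online for sparsification, where inputs may be reweighted. Acting randomly and then treating small leftover components is the method of Beck \cite{Bec91} for the local lemma. Lemma~\ref{lem:paving} extends the random paving argument of Bourgain and Tzafriri \cite{BT91}, as presented by Tropp \cite{Tro08}, to dependent sets, using the theorem of Park and Pham \cite{PP24}. The pairing of vectorization with \cite{BBvH23} follows Bansal, Jiang, and Meka \cite{BJM23}. The variance correction in our potential is the one used for matrix martingales \cite{Tro11}. Our lower bounds use the guessing device of \cite{KRR24}.

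\section{Discrepancy Lower Bounds}

We first build adaptive adversaries in small dimension. An oblivious adversary then imitates them by guessing.

\subsection{Lower Bounds: Guessing the Signs}

\begin{definition}[Trap]
A \emph{$(k,m,\eps)$-trap of value $D$} is a rule that presents $m$ vectors in $\RR^k$, each depending on the signs given to the earlier ones, and then a final batch of vectors determined by these $m$ signs. For every choice of all the signs, the whole sequence must be a $(k,\eps)$-frame, and its discrepancy must be at least $D$.
\end{definition}

\noindent
Zero vectors are allowed, so we may pad a trap to have a fixed length. Also, any vector $\bv$ with $\|\bv\|\le1$ in the final batch can be replaced by $\lceil1/\eps\rceil$ copies of $\bv/\sqrt{\lceil1/\eps\rceil}$. We call this \emph{subdividing} $\bv$.

\begin{lemma}\label{lem:guess}
Let $n$ be large. If there is a $(k,m,\eps)$-trap of value $D$ with $k\le\log n$ and $m\le\frac12\log n$, then $\Don(n,\eps)\ge D$.
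\end{lemma}

\begin{proof}
Play $N=\lfloor n/k\rfloor$ copies of the trap one after another, on orthogonal coordinate subspaces, and fill the remaining coordinates with subdivided basis vectors. In each copy, feed the trap $m$ independent uniform guesses in place of the algorithm's signs. This gives a random $(n,\eps)$-frame that is independent of the algorithm.

Each guess is independent of everything the algorithm has seen when it chooses the corresponding sign. So, conditionally on the earlier copies, all guesses in a copy are correct with probability $2^{-m}$. In that case the discrepancy is at least $D$. The probability that this never happens is at most $\exp(-N2^{-m})\le\exp(-\sqrt n)$. By averaging, the same bound holds for some fixed frame.
\end{proof}

\subsection{A Tournament: Proof of Theorem~\ref{thm:main}, Part 3}

Fix $d\ge1$ and let $\eta=1/(d+2\sqrt d)$. We build a graph, presenting the vector $\sqrt\eta(\be_i+\be_j)$ for each edge $\{i,j\}$. Call a vertex a \emph{$(+,a)$-vertex} if it has degree $a$ and all its edges have sign $+1$. Define $(-,b)$-vertices similarly.

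The following procedure $P(a,b)$, a form of the Erd\H{o}s--Szekeres recursion, works on fresh vertices and returns a $(+,a)$-vertex or a $(-,b)$-vertex. If $a=0$ or $b=0$, return a fresh vertex. Otherwise run $P(a-1,b)$ and $P(a,b-1)$. If either returns a vertex of a desired type, we are done. If not, we hold a $(+,a-1)$-vertex and a $(-,b-1)$-vertex, and we present the edge between them. Whichever sign it gets, one endpoint is of a desired type.

By induction, $P(d,d)$ builds a forest of maximum degree at most $d$ on at most $\binom{2d}d\le4^d$ vertices. The adjacency matrix of such a forest has norm at most $2\sqrt d$. Hence the presented vectors satisfy $\sum\bv\bv^\top\preceq\eta(d+2\sqrt d)\bI=\bI$. For the final batch, subdivide the vectors of a spectral decomposition of $\bR=\bI-\sum\bv\bv^\top$.

Let $i$ be the returned vertex. Before the final batch, the signed sum has $(i,i)$ entry $\pm\eta d$. The final batch changes this entry by at most $R_{ii}=1-\eta d$. We thus have a $(4^d,4^d,2/d)$-trap of value $2\eta d-1\ge1-4/\sqrt d$. Take $d=\lfloor\frac12\log_4\log n\rfloor$. Then $4^d\le\sqrt{\log n}$ and $2/d\le6/\log\log n$ for large $n$, so Lemma~\ref{lem:guess} gives the claim. \qed

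\subsection{A Potential Argument: Proof of Theorem~\ref{thm:main}, Part 2}\label{sec:potential}

Here the adversary keeps each input orthogonal to the gradient of an exponential potential, in the spirit of \cite{Spe77}.

\begin{lemma}\label{lem:trap}
Let $d=\lfloor1/\eps\rfloor$, and let $k$ be even with $4\le k\le e^{d/25}$. Then there is a $(2k+1,kd/2,\eps)$-trap of value $\sqrt{\eps\log k}/60$.
\end{lemma}

\begin{proof}
Label the coordinates $0,1,1',\dots,k,k'$, and let $\bM$ be the current signed sum. Put
\[
\alpha=5\sqrt{(\log k)/d}\le1,\qquad y_i=2M_{ii'}/\eps,\qquad g_i=e^{\alpha y_i},\qquad\Psi=\sum_{i=1}^kg_i.
\]
We play up to $d$ rounds, stopping if $\max_ig_i\ge k/2$ at the start of a round. In a round, sort the $g_i$ and pair consecutive ones. For a pair with $g_i\ge g_j$, let $u_i=g_j/(g_i+g_j)$ and $u_j=1-u_i$, and present
\[
\bv=\sqrt{\eps u_i/2}\,(\be_i+\be_{i'})+\sqrt{\eps u_j/2}\,(\be_j-\be_{j'}).
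\]
Then $\|\bv\|^2=\eps$. The vectors in one round are orthogonal, so over all rounds $\sum\bv\bv^\top\preceq d\eps\bI\preceq\bI$.

A sign $x$ adds $xu_i$ to $y_i$ and $-xu_j$ to $y_j$. We have $g_iu_i=g_ju_j$, and $e^s\ge1+s+s^2/3$ for $s\ge-1$. So, for either sign, $\Psi$ increases by at least
\[
\frac{\alpha^2}3(g_iu_i^2+g_ju_j^2)=\frac{\alpha^2}3\cdot\frac{g_ig_j}{g_i+g_j}\ge\frac{\alpha^2}6g_j.
\]
In particular $\Psi\ge k$ always. The smaller members of the pairs sum to at least $(\Psi-\max_ig_i)/2\ge\Psi/4$. Each round therefore multiplies $\Psi$ by at least $1+\alpha^2/24\ge e^{\alpha^2/25}$, and after $d$ full rounds $\Psi\ge k^2$. Whether or not we stop early, some $g_i\ge k/2\ge\sqrt k$ at the end. For this $i$,
\[
M_{ii'}\ge\frac\eps2\cdot\frac{\log k}{2\alpha}=\frac{\eps\sqrt{d\log k}}{20}\ge\frac{\sqrt{\eps\log k}}{30}.
\]

It remains to complete the frame without letting the algorithm undo this. Let $\bR=\bI-\sum\bv\bv^\top$ and
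\[
\bm F=\tfrac12(\be_i\be_{i'}^\top+\be_{i'}\be_i^\top)-R_{ii'}\,\be_0\be_0^\top.
\]
Coordinate $0$ is untouched, so $\Tr(\bm F\bR)=0$ and $\Tr(\bm F\bM)=M_{ii'}$. Also $\|\bm F\|_*\le2$. The symmetric matrix $\bR^{1/2}\bm F\bR^{1/2}$ is traceless, so it has zero diagonal in some orthonormal basis $(\bm b_j)$. Let the final batch consist of the vectors $\bR^{1/2}\bm b_j$, subdivided. Their outer products sum to $\bR$, and each satisfies $\bv^\top\bm F\bv=0$. Hence $\Tr(\bm F\bM)$ is unchanged by the final batch, and at the end $\|\bM\|\ge\sqrt{\eps\log k}/60$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, Part 2]
Since $\Don$ is nondecreasing in $\eps$, we may assume $\eps\le1/35$, so that $e^{d/25}\ge4$. Let $k$ be the largest even integer at most $\min\{\eps\log n,e^{d/25}\}$. Then $k\ge4$ and $\log k\gtrsim\min\{\log(\eps\log n),1/\eps\}$. Moreover $2k+1\le\log n$ and $kd/2\le\frac12\log n$. Now combine Lemmas~\ref{lem:guess} and~\ref{lem:trap}.
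\end{proof}

\section{Deferred Hyperbolic Cosine Algorithm}

\subsection{Linear Algebra Preliminaries}

We use two standard facts \cite[Chapters IX and X]{Bha97}. The Golden--Thompson inequality states that $\Tr e^{\bX+\bY}\le\Tr(e^{\bX}e^{\bY})$ for symmetric $\bX,\bY$. For $\bX,\bY\succeq\bm0$, we have
\begin{equation}\label{eq:sqrt}
\|\bX^{1/2}-\bY^{1/2}\|\le\|\bX-\bY\|^{1/2}.
\end{equation}

For $\bY\succ\bm0$ and $\bW\succeq\bm0$, define
\begin{equation}
\psi(\bY,\bW)=\log\det(\bY+\bW)-\log\det\bY=\log\det(\bI+\bW^{1/2}\bY^{-1}\bW^{1/2}).
\end{equation}
This is nonnegative, nonincreasing in $\bY$, and nondecreasing in $\bW$. The next lemma says that its second-order variation is controlled by its first-order variation, uniformly in $\bW$.

\begin{lemma}\label{lem:logdet}
Let $\bY\succ\bm0$ and $\bA,\bW\succeq\bm0$, with $\Tr(\bA\bY^{-1})\le a\le\frac18$. There is $\ell\in[0,a]$ such that, for all $s\in[-1,2]$, we have $\bY+s\bA\succ\bm0$ and
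\begin{equation}
\psi(\bY+s\bA,\bW)\le\psi(\bY,\bW)-s\ell+16a\ell.
\end{equation}
\end{lemma}

\begin{proof}
For $s\ge-1$ we have $\bY+s\bA\succeq(1-a)\bY\succeq\bY/2$. Put
\[
\bP=\bA^{1/2}(\bY+s\bA)^{-1}\bA^{1/2},\qquad\bQ=\bA^{1/2}(\bY+\bW+s\bA)^{-1}\bA^{1/2},
\]
so that $\bm0\preceq\bQ\preceq\bP\preceq2a\bI$. Let $\varphi(s)=\psi(\bY+s\bA,\bW)$ and $\ell(s)=-\varphi'(s)=\Tr(\bP-\bQ)\ge0$. Then
\[
-\ell'(s)=\varphi''(s)=\Tr\big((\bP-\bQ)(\bP+\bQ)\big)\in[0,4a\ell(s)].
\]
Set $\ell=\ell(0)\le a$. The display gives $\ell(s)\le e^{4a}\ell\le2\ell$ for all $s\ge-1$, and hence $\varphi''(s)\le8a\ell$. Taylor's theorem and $s^2\le4$ finish the proof.
\end{proof}

\subsection{The Hyperbolic Cosine on Hidden Blocks}

For $\alpha>0$, define
\begin{equation}
\Phi(\bM,\bQ)=\Tr e^{\alpha\bM-\alpha^2\bQ/2}+\Tr e^{-\alpha\bM-\alpha^2\bQ/2}.
\end{equation}
At $\bQ=\bm0$ this is twice the potential $\Tr\cosh(\alpha\bM)$ of \cite{Zou12,KZ23}. By the \emph{MHC rule} we mean the following. Start from $\bM=\bQ=\bm0$. On receiving a symmetric $\bB_t$, add $\bB_t^2$ to $\bQ$, choose $x_t\in\{\pm1\}$ to minimize $\Phi(\bM+x_t\bB_t,\bQ)$, and add $x_t\bB_t$ to $\bM$.

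\begin{lemma}\label{lem:mhc}
Suppose there are mutually orthogonal subspaces, each of dimension at most $r$, such that the range of every $\bB_t$ lies in one of them. Then the MHC rule achieves
\begin{equation}
\Big\|\sum_tx_t\bB_t\Big\|\le\frac{\log(2r)}\alpha+\frac\alpha2\Big\|\sum_t\bB_t^2\Big\|.
\end{equation}
\end{lemma}

\begin{proof}
The matrices $\bM$ and $\bQ$ are block diagonal with respect to these subspaces. So $\Phi$ is a constant plus a sum of potentials $\Phi_U$, one for each subspace $U$. Step $t$ affects only one $\Phi_U$, and therefore $x_t$ minimizes that term. For any symmetric $\bH$, the Golden--Thompson inequality gives
\[
\frac12\sum_{x=\pm1}\Tr e^{\bH+\alpha x\bB_t-\alpha^2\bB_t^2/2}\le\Tr\big(e^{\bH}\cosh(\alpha\bB_t)e^{-\alpha^2\bB_t^2/2}\big)\le\Tr e^{\bH},
\]
since $\cosh s\le e^{s^2/2}$. Applying this to both halves of $\Phi_U$ shows that $\Phi_U$ never increases. Thus $\Phi_U\le2r$ for every $U$, whence $\pm\alpha\bM-\alpha^2\bQ/2\preceq\log(2r)\bI$.
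\end{proof}

\subsection{Vectorization}

Inputs of very small trace will be handled by the following combination of known results.

\begin{proposition}\label{prop:vec}
Let $n\ge2$ and $f>0$. There is an online algorithm that, on any fixed symmetric $\bA_t\in\RR^{n\times n}$ with $\|\bA_t\|_F\le f$ and $\sum_t\bA_t^2\preceq\sigma^2\bI$, and for any $u>0$, achieves with probability at least $1-3e^{-u^2/2}$
\begin{equation}
\Big\|\sum_tx_t\bA_t\Big\|\lesssim\sigma+\sqrt{f\sigma}\,(\log n)^{3/4}+fu.
\end{equation}
\end{proposition}

\begin{proof}
Let $\bB\in\RR^{n^2\times T}$ have the vectorized $\bA_t$ as columns, and let $\bU$ be $\bB/f$ stacked on top of $\bI_T$. Apply Theorem~\ref{thm:triplet} to the columns of $\bU/\sqrt2$. Multiplying its conclusion by $(\bU^\top\bU)^{-1}\bU^\top$ shows that $\bm x/\sqrt2$ is a sum of three centered Gaussian vectors, each with covariance $\bm\Sigma=(\bI+\bB^\top\bB/f^2)^{-1}$. So $\sum_tx_t\bA_t/\sqrt2$ is a sum of three dependent copies of $\bX=\sum_ty_t\bA_t$, where $\bm y\sim\mathcal N(\bm0,\bm\Sigma)$.

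Since $\bm\Sigma\preceq\bI$, we have $\sigma(\bX)^2:=\|\EE\bX^2\|\le\sigma^2$. The covariance matrix of the entries of $\bX$ is $\bB\bm\Sigma\bB^\top$, whose norm $v(\bX)^2$ is at most $f^2$. Bandeira, Boedihardjo, and van Handel \cite{BBvH23} proved that every centered symmetric Gaussian matrix satisfies
\[
\EE\|\bX\|\le2\sigma(\bX)+O\big(\sqrt{v(\bX)\sigma(\bX)}\,(\log n)^{3/4}\big).
\]
Finally, $\|\bX\|$ is an $f$-Lipschitz function of a standard Gaussian vector, so it exceeds its mean by $fu$ with probability at most $e^{-u^2/2}$.
\end{proof}

\subsection{Paving by Spread Sets}

\begin{definition}[Spread]
A random set $\sE\subseteq[m]$ is \emph{$p$-spread} if $\PP[J\subseteq\sE]\le p^{|J|}$ for all $J\subseteq[m]$.
\end{definition}

\noindent
We compare spread sets with independent ones through the following form of the Kahn--Kalai conjecture.

\begin{proposition}[Park and Pham \cite{PP24}]\label{prop:pp}
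There is an absolute constant $K$ with the following property. Let $\sF$ be a family of subsets of $[m]$ closed under taking supersets. Suppose that a random set containing each element independently with probability $p$ lies in $\sF$ with probability less than $\frac12$. Put $q=p/(K\log(2m))$. Then there is a family $\sG$ such that every member of $\sF$ contains a member of $\sG$, and $\sum_{I\in\sG}q^{|I|}\le\frac12$.
\end{proposition}

\begin{lemma}\label{lem:paving}
Let $L$ be a sufficiently large integer and let $0<\mu<\Lambda$. Let $\bH=(\bH_{ef})_{e,f\in[m]}$ be a symmetric block matrix with $m\le e^{2L}$ and total dimension at most $e^{5L}$. Suppose that
\[
\|\bH\|\le\Lambda,\qquad\max_{e,f}\|\bH_{ef}\|\le\mu,\qquad\max_e\sum_f\|\bH_{ef}\|^2\le\Lambda^2.
\]
If $\sE$ is $p$-spread with $p\le\mu^2/(\Lambda L)^2$, then $\PP[\|\bH_{\sE,\sE}\|>45L\mu]\le e^{-2L}$.
\end{lemma}

\begin{proof}
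Let $p_1=\mu^2/\Lambda^2$ and $\omega(J)^2=\max_e\sum_{f\in J}\|\bH_{ef}\|^2$. Fix $e$ and put $b_f=\|\bH_{ef}\|^2/\mu^2\in[0,1]$. If $J$ is $p_1$-spread, expanding the product gives
\[
\EE\prod_{f\in J}e^{b_f}\le\prod_f\big(1+p_1(e^{b_f}-1)\big)\le\exp\Big(2p_1\sum_fb_f\Big)\le\exp(2).
\]
Summing over $e$ gives $\EE\exp(\omega(J)^2/\mu^2)\le e^{3L}$. Consequently
\begin{equation}\label{eq:omega}
\EE\,\omega(J)^2\le3L\mu^2,\qquad\PP[\omega(J)^2>6L\mu^2]\le e^{-3L}.
\end{equation}

\emph{Independent sets.} Let $X$ and $X'$ be independent, each containing every index independently with probability $p_1$. The matrix Chernoff inequality \cite[Theorem 5.1.1]{Tro15} states that independent $N\times N$ matrices $\bm0\preceq\bR_e\preceq R\bI$ satisfy $\EE\|\sum_e\bR_e\|\le2\|\sum_e\EE\bR_e\|+R\log N$. Apply it, conditionally on $X'$, to $\bR_e=\bm1\{e\in X\}\bH_{e,X'}^\top\bH_{e,X'}$, with $R=\omega(X')^2$. Together with \eqref{eq:omega} this gives
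\[
\EE\|\bH_{X,X'}\|^2\le2p_1\Lambda^2+5L\cdot3L\mu^2\le16L^2\mu^2.
\]
Now let $I$ be a uniformly random subset of $[m]$. The off-diagonal part of $\bH_{X,X}$ equals $4\,\EE_I\bH_{X\cap I,X\setminus I}$, where submatrices are padded with zeros. For fixed $I$, the matrix $\bH_{X\cap I,X\setminus I}$ is distributed as a submatrix of $\bH_{X,X'}$. Hence $\EE\|\bH_{X,X}\|\le\mu+16L\mu\le17L\mu$.

\emph{Spread sets.} The family $\sF=\{J:\|\bH_{J,J}\|>40L\mu\}$ is closed under taking supersets, and $\PP[X\in\sF]<\frac12$ by Markov's inequality. Take $q$ and $\sG$ from Proposition~\ref{prop:pp} applied with $p_1$. The members of $\sG$ are nonempty, and $p/q\le e^{-3}$ for large $L$.

Suppose that $\|\bH_{\sE,\sE}\|>45L\mu$ and $\omega(\sE)^2\le6L\mu^2$. Deleting a set $J\subseteq\sE$ of size at most $L$ lowers the norm by at most $2\|\bH_{J,\sE}\|\le2\sqrt L\,\omega(\sE)<5L\mu$. So $\sE\setminus J\in\sF$ for every such $J$. We may therefore extract from $\sE$, one at a time, disjoint members $I_1,\dots,I_j$ of $\sG$ until their total size exceeds $L$. By spreadness, the probability that $\sE$ contains such a collection is at most
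\[
\Big(\frac pq\Big)^L\sum_{j\ge1}\Big(\sum_{I\in\sG}q^{|I|}\Big)^j\le e^{-3L}.
\]
Adding the second bound of \eqref{eq:omega} for $\sE$ proves the lemma.
\end{proof}

\subsection{General Analysis: Proof of Theorem~\ref{thm:alg}}\label{sec:proof}

Write $\bA_t=\bA_t^+-\bA_t^-$ for the decomposition into positive and negative parts, and replace $\bA_t$ by $(\bA_t^+\oplus\bA_t^-)/\sigma$. This doubles the dimension and costs a factor of $2$ in the final bound. So we may assume that $n\ge2$, that $\bA_t\succeq\bm0$, and that
\begin{equation}\label{eq:norm}
\sum_t\tau_t\bA_t\preceq\bI,\qquad\tau_t=\Tr\bA_t.
\end{equation}
For a large absolute integer $L_0$, set
\[
L=\max\{L_0,\lceil\log(n/\delta)\rceil\},\qquad\beta=90\log L,\qquad z=\sqrt{20\beta}.
\]
It suffices to achieve discrepancy $O(\sqrt{\log L})$ with probability at least $1-e^{-L}$. We treat three classes of inputs separately.

Inputs with $\tau_t>1/z$ get sign $+1$. By \eqref{eq:norm}, their sum has norm at most $z$.

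Inputs with $\tau_t<L^{-2}$ go to Proposition~\ref{prop:vec}. Since $\|\bA_t\|_F\le\tau_t$ and $\bA_t^2\preceq\tau_t\bA_t$, we may take $f=L^{-2}$, $\sigma=1$, and $u=L$. Their signed sum has norm $O(1)$, except with probability $3e^{-L^2/2}$.

The remaining inputs go to Algorithm~\ref{alg}. Relabel them $1,\dots,m$, and set $\brho_t=\bA_t/\tau_t$ and $\kappa_{st}=\Tr(\brho_s\brho_t)\ge0$. From \eqref{eq:norm} and $\tau_t\ge L^{-2}$,
\begin{equation}\label{eq:mass}
\sum_t\brho_t\preceq L^4\bI,\qquad m\le nL^4\le e^{2L},\qquad\sum_t\kappa_{st}\le L^4\text{ for all }s.
\end{equation}
Let $N(s)=\{s\}\cup\{t:\kappa_{st}\ge L^{-2}\}$. Then $|N(s)|\le2L^6$, and $t\in N(s)$ if and only if $s\in N(t)$. Let $\sE$ be the final set of alarms and $\sB$ the set of deferred indices. By construction,
\begin{equation}\label{eq:sep}
\sE\subseteq\sB\subseteq\bigcup_{e\in\sE}N(e),\qquad\kappa_{ef}<L^{-2}\text{ for distinct }e,f\in\sE.
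\end{equation}
The signs of deferred inputs have no effect on $\bZ$, $\bS$, or $\sE$. The analysis consists of four claims.

\medskip\noindent
\textbf{Claim 1:} At all times $\bZ\pm\bS\succ\bm0$. Moreover, $\sE$ is $L^{-90}$-spread.

\begin{proof}
Write $\bY^\pm=\bZ\pm\bS$. An alarm only increases these matrices. At a step with a random sign, put $a=20\tau_t/z$. Then $\Tr(\bA_t(\bY^\pm)^{-1})\le a\le1/\beta$, and $z\tau_t=\beta a\le1$. The step adds $(\beta a\pm x_t)\bA_t$ to $\bY^\pm$, with coefficient in $[-1,2]$. So Lemma~\ref{lem:logdet} applies, and positivity is preserved.

Fix $J\subseteq[m]$, and let a subscript $t$ denote values after step $t$. Define
\[
\bW_t=z\sum_{j\in J,\ j>t}\brho_j,\qquad\Psi_t=\psi(\bY_t^+,\bW_t)+\psi(\bY_t^-,\bW_t)+3|J\cap\sE_t|.
\]
The $\bW_t$ are deterministic because the adversary is oblivious. We show that $e^{\beta\Psi_t}$ is a supermartingale. The type of step $t$ is determined by the past, so we may consider each type separately.

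Suppose $t\in J$ raises an alarm. Then $\bY^\pm+\bW$ is unchanged, while $\log\det\bY^\pm$ increases by
\[
\log\det\big(\bI+z\brho_t^{1/2}(\bY^\pm_{t-1})^{-1}\brho_t^{1/2}\big)\ge\log\big(1+z\Tr(\brho_t(\bY^\pm_{t-1})^{-1})\big).
\]
This is nonnegative for both signs and exceeds $\log21>3$ for one of them. So $\Psi_t\le\Psi_{t-1}$. At any other deferred step, $\bY^\pm$ does not decrease and $\bW$ does not increase, so again $\Psi_t\le\Psi_{t-1}$.

At a step with a random sign, first replace $\bW_{t-1}$ by $\bW_t$, which cannot increase $\psi$. Lemma~\ref{lem:logdet} then gives $\ell_+,\ell_-\in[0,a]$, determined by the past, such that
\[
\Psi_t-\Psi_{t-1}\le-x_t(\ell_+-\ell_-)-(\beta-16)\,a\,(\ell_++\ell_-).
\]
Since $(\ell_+-\ell_-)^2\le a(\ell_++\ell_-)$ and $\beta\ge32$,
\[
\EE_{x_t}e^{\beta(\Psi_t-\Psi_{t-1})}\le\exp\Big(\Big(\frac{\beta^2}2-\beta(\beta-16)\Big)a(\ell_++\ell_-)\Big)\le1.
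\]

Finally, $\Psi_0=2\log\det(\bI+\sum_{j\in J}\brho_j)\le2|J|$, while $\Psi_m\ge3|J|$ if $J\subseteq\sE$. Markov's inequality gives $\PP[J\subseteq\sE]\le e^{-\beta|J|}=L^{-90|J|}$.
\end{proof}

We next separate the strong interactions between inputs from the weak ones. Let $\bV_t=\brho_t^{1/2}$, and let $\bK$ be the block Gram matrix with $\bK_{st}=\bV_s\bV_t$. Then $\bK\succeq\bm0$, $\|\bK\|=\|\sum_t\brho_t\|\le L^4$, and $\|\bK_{st}\|_F^2=\kappa_{st}$.

Set $\theta=L^{-24}$. Let $\bPi_t$ project onto the eigenspaces of $\brho_t$ with eigenvalue at least $\theta$, so that $\bPi_t$ has rank at most $L^{24}$. Split $\bK=\bK^\sharp+\bK^\flat$, where
\[
\bK^\sharp_{st}=\begin{cases}\bPi_s\bK_{st}\bPi_t&\text{if }\kappa_{st}\ge\theta,\\ \bm0&\text{otherwise.}\end{cases}
\]
Let $\Gamma$ be the graph on $[m]$ joining distinct $s,t$ when $\kappa_{st}\ge\theta$. By \eqref{eq:mass}, $\Gamma$ has maximum degree at most $L^{28}$. Likewise each block row of $\bK^\sharp$ has at most $L^{28}$ nonzero blocks, each of norm at most $1$, so $\|\bK^\sharp\|\le L^{28}$. Using $\|(\bI-\bPi_t)\bV_t\|\le\sqrt\theta$ and $\|\bV_t\|\le1$, we get
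\begin{equation}\label{eq:flat}
\|\bK^\flat_{st}\|\le2L^{-12},\qquad\|\bK^\flat_{st}\|_F^2\le\kappa_{st},\qquad\|\bK^\flat\|\le2L^{28}.
\end{equation}

\medskip\noindent
\textbf{Claim 2:} With probability at least $1-2e^{-2L}$, both of the following hold:
\begin{enumerate}
\item[(a)] $\|\bK^\flat_{\sB,\sB}\|\le L^{-4}$.
\item[(b)] Every connected component of the induced graph $\Gamma[\sB]$ has at most $2L^7$ vertices, of which fewer than $L$ are alarms.
\end{enumerate}

\begin{proof}
For (a), define a block matrix $\bH$ by $\bH_{ef}=\bK^\flat_{N(e),N(f)}$. Its dimension is at most $2L^6mn\le e^{5L}$. Each $N(e)$ has at most $2L^6$ elements, and each index lies in at most $2L^6$ of these sets. So \eqref{eq:mass} and \eqref{eq:flat} give
\[
\|\bH_{ef}\|\le4L^{-6}=:\mu,\qquad\|\bH\|\le4L^{34}=:\Lambda,\qquad\sum_f\|\bH_{ef}\|^2\le(2L^6)^2L^4\le\Lambda^2.
\]
As $\mu^2/(\Lambda L)^2=L^{-82}$, Claim 1 and Lemma~\ref{lem:paving} show that $\|\bH_{\sE,\sE}\|\le180L^{-5}\le L^{-4}$, except with probability $e^{-2L}$. By \eqref{eq:sep}, $\bK^\flat_{\sB,\sB}$ is a principal submatrix of $\bH_{\sE,\sE}$.

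For (b), let $\Gamma^3$ join distinct vertices at distance at most $3$ in $\Gamma$. Its maximum degree is at most $2L^{84}$, so it has at most $m(2eL^{84})^L$ connected vertex sets of size $L$. By Claim 1, the probability that $\sE$ contains one is at most $e^{2L}(2eL^{-6})^L\le e^{-2L}$. Suppose it does not. Assign to each $t\in\sB$ an alarm $e(t)$ with $t\in N(e(t))$, taking $e(t)=t$ if $t\in\sE$. Then $e(t)$ equals $t$ or is adjacent to $t$ in $\Gamma$. So the alarms assigned to a component of $\Gamma[\sB]$ form a connected set in $\Gamma^3$, and there are fewer than $L$ of them. Each is assigned to at most $2L^6$ indices.
\end{proof}

From now on we work on the event of Claim 2. The rest of the argument is deterministic.

\medskip\noindent
\textbf{Claim 3:} The randomly signed inputs contribute $\|\bS\|\le5z$.

\begin{proof}
By Claim 1 and \eqref{eq:norm}, $\|\bS\|\le\|\bZ\|\le z(2+\|\sum_{e\in\sE}\brho_e\|)$. The last norm equals $\|\bK_{\sE,\sE}\|$, which by (a) is at most $\|\bK^\sharp_{\sE,\sE}\|+1$. Each block row of $\bK^\sharp_{\sE,\sE}$ has a diagonal block of norm at most $1$. By (b) it has fewer than $L$ other nonzero blocks, and by \eqref{eq:sep} each has norm at most $\sqrt{\kappa_{ef}}<1/L$. Hence $\|\bK^\sharp_{\sE,\sE}\|\le2$.
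\end{proof}

\medskip\noindent
\textbf{Claim 4:} The deferred inputs can be signed online so that $\|\sum_{t\in\sB}x_t\bA_t\|\lesssim\sqrt{\log L}$.

\begin{proof}
We replace the deferred inputs by surrogates that split exactly into blocks. Put $\eta=L^{-4}$, $\bPi=\bigoplus_{t\in\sB}\bPi_t$, and
\[
\wt\bK=\bK^\sharp_{\sB,\sB}+2\eta\bPi.
\]
By (a), $\bK^\sharp_{\sB,\sB}\succeq-\eta\bI$, and this matrix is unchanged by multiplication by $\bPi$ on either side. Therefore
\begin{equation}\label{eq:tilde}
\wt\bK=\bPi\wt\bK\bPi\succeq\eta\bPi,\qquad\|\wt\bK-\bK_{\sB,\sB}\|\le3\eta.
\end{equation}
The block $\wt\bK_{st}$ is known once $\bA_s$ and $\bA_t$ have arrived. On the range of $\bPi$ the matrix $\wt\bK$ is positive definite, and the Cholesky factors of its leading principal submatrices extend one another. So, when $t$ is deferred, the algorithm can compute $\wt\bV_t\in\RR^{nT\times n}$ with $\wt\bV_t=\wt\bV_t\bPi_t$ and $\wt\bV_s^\top\wt\bV_t=\wt\bK_{st}$ for all deferred $s\le t$. (Off the event of Claim 2 the factorization may fail, in which case the remaining deferred signs are arbitrary.) The algorithm chooses $x_t$ by the MHC rule, with $\alpha=\sqrt{\log L}$, applied to
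\[
\bB_t=\tau_t\wt\bV_t\wt\bV_t^\top.
\]

If $s$ and $t$ lie in different components of $\Gamma[\sB]$, then $\wt\bK_{st}=\bm0$, so $\bB_s$ and $\bB_t$ have orthogonal ranges. By (b), the ranges within one component span a space of dimension at most $2L^7\cdot L^{24}=2L^{31}$. The components merge over time and are known only at the end, but Lemma~\ref{lem:mhc} does not require the rule to know them.

To bound the variance, note that $\|\wt\bK_{tt}\|\le2$, so $\bB_t^2\preceq2\tau_t^2\wt\bV_t\wt\bV_t^\top$. Let $\bD=\bigoplus_{t\in\sB}\tau_t\bI$, which has norm at most $1$. By \eqref{eq:norm} and \eqref{eq:tilde},
\[
\Big\|\sum_{t\in\sB}\bB_t^2\Big\|\le2\|\bD\wt\bK\bD\|\le2\|\bD\bK_{\sB,\sB}\bD\|+6\eta=2\Big\|\sum_{t\in\sB}\tau_t\bA_t\Big\|+6\eta\le4.
\]
Lemma~\ref{lem:mhc} now gives $\|\sum_{t\in\sB}x_t\bB_t\|\le34\sqrt{\log L}$.

It remains to return to the actual inputs. Let $\bX=\bigoplus_{t\in\sB}x_t\tau_t\bI$, so $\|\bX\|\le1$. Taking polar decompositions of the block rows $(\bV_t)_{t\in\sB}$ and $(\wt\bV_t)_{t\in\sB}$ shows that
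\[
\Big\|\sum_{t\in\sB}x_t\bA_t\Big\|=\big\|\bK_{\sB,\sB}^{1/2}\bX\bK_{\sB,\sB}^{1/2}\big\|,\qquad\Big\|\sum_{t\in\sB}x_t\bB_t\Big\|=\big\|\wt\bK^{1/2}\bX\wt\bK^{1/2}\big\|.
\]
By \eqref{eq:sqrt} and \eqref{eq:tilde}, these differ by at most $\sqrt{3\eta}\,(\|\bK_{\sB,\sB}\|^{1/2}+\|\wt\bK\|^{1/2})\le\sqrt3L^{-2}\cdot3L^2\le6$.
\end{proof}

Adding the contributions of the large, small, randomly signed, and deferred inputs gives discrepancy $O(\sqrt{\log L})$. The failure probability is at most $3e^{-L^2/2}+2e^{-2L}\le e^{-L}\le\delta$. This proves Theorem~\ref{thm:alg}. \qed

\subsection{Frames: Proofs of Theorem~\ref{thm:main}, Part 1, and Proposition~\ref{prop:det}}

For an $(n,\eps)$-frame, the matrices $\bA_t=\bv_t\bv_t^\top$ satisfy \eqref{eq:var} with $\sigma^2=\eps$. Theorem~\ref{thm:alg} with $\delta=\frac12$ gives Part 1 of Theorem~\ref{thm:main}.

For the upper bound in Proposition~\ref{prop:det}, use Lemma~\ref{lem:mhc} with $r=n$ and $\alpha=\sqrt{(\log n)/\eps}$. For the lower bound we may again assume $\eps\le1/35$. The signs of a deterministic algorithm can be computed in advance, so a trap can be played against it with no guessing. Apply Lemma~\ref{lem:trap} with the largest even $k\le\min\{(n-1)/2,e^{d/25}\}$, and fill the unused coordinates with subdivided basis vectors. \qed

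\subsection{Partitions and Graphs: Proofs of Corollaries~\ref{cor:part} and~\ref{cor:graph}}

\begin{proof}[Proof of Corollary~\ref{cor:part}]
Route each vector down a binary tree with $r$ leaves. Each internal node runs an independent copy of Theorem~\ref{thm:alg} with failure probability $\delta/r$, and sends a vector left or right according to its sign. The input of a node depends only on the randomness of its ancestors, so it is oblivious to the node's own.

Put $\lambda=C\sqrt{\eps\log\log(8nr/\delta)}$, and define $b_0=1$ and $\sqrt{b_{j+1}}=\sqrt{b_j/2}+\lambda$. A node at depth $j$ uses $\sigma^2=\eps b_j$. If the outer products it receives sum to norm at most $b_j$ and it succeeds, then those passed to either child sum to norm at most $(b_j+\lambda\sqrt{b_j})/2\le b_{j+1}$. A union bound over the nodes and the estimate $\sqrt{b_j}\le2^{-j/2}+4\lambda$ complete the proof.
\end{proof}

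\begin{proof}[Proof of Corollary~\ref{cor:graph}]
The edge $\{i,j\}$ corresponds to $\bA=\be_i\be_j^\top+\be_j\be_i^\top$, for which $\|\bA\|_*=2$ and $|\bA|=\be_i\be_i^\top+\be_j\be_j^\top$. So \eqref{eq:var} holds with $\sigma^2=2d$. Apply Theorem~\ref{thm:alg} with $T=n^2$ and $\delta=n^{-3}$, and take a union bound over prefixes.
\end{proof}

\end{document}
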